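# Dense orbits in nearly integrable Hamiltonian systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth integrable Hamiltonian $H_0(I)$ with at least four actions has arbitrarily small $C^\infty$ time-periodic perturbations with an orbit that is dense in the whole phase space. The same holds on an energy surface for autonomous systems with at least five degrees of freedom. This answers a question of Herman in these dimensions.

## 1. Results

The quasi-ergodic hypothesis of Ehrenfest and Birkhoff says that a typical Hamiltonian has a dense orbit on a typical energy surface. Herman [H] asked for a single example in the KAM regime: a smooth Hamiltonian close to $\frac12|I|^2$ with a dense orbit on an energy surface. The best previous results known to me are the following.

* In three degrees of freedom, there are perturbations of $\frac12|I|^2$ with an orbit closure of maximal Hausdorff dimension (Kaloshin–Saprykina [KS]) or of large measure (Kaloshin–Zhang–Zheng [KZZ]).
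* Guardia and Kaloshin [GK] consider $H_0(I)+\varepsilon H_1(\varphi,I,t)$ with two actions and $H_0$ strictly convex. For $r\ge2018$, a $C^r$-dense set of $H_1$ and a suitable $\varepsilon$, they find an orbit whose closure contains all KAM tori of a fixed Diophantine class.
* Dense orbits are known for perturbations of certain degenerate integrable systems [K, FS], and for $C^1$-generic symplectic maps [ABC].

Work on Arnold diffusion and instability [KZ, CX, FPSS] and on transitive laminations [NP, P] does not give dense orbits near a nondegenerate integrable system. We obtain such orbits.

**Theorem A.** *Let $n\ge4$, let $U\subset\mathbb R^n$ be open and connected, and let $H_0\in C^\infty(U)$. For all $r$ and $\varepsilon>0$ there is $P\in C^\infty(\mathbb T^n\times\mathbb R^n\times\mathbb T)$, vanishing for $I\notin U$ and with $\|P\|_{C^r}<\varepsilon$, such that $H_0(I)+P(\varphi,I,t)$ has a residual set of forward orbits dense in $\mathbb T^n\times U\times\mathbb T$.*

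**Theorem B.** *Let $d\ge5$ and let $X_0=H_0^{-1}(c)\subset\mathbb R^d$ be a compact connected regular level of a smooth function. There are arbitrarily $C^\infty$-small $P(\theta,I)$ such that $H_0+P$ has a dense orbit on $\{H_0+P=c\}$. In particular this holds for $H_0=\frac12|I|^2$.*

No convexity or nondegeneracy is assumed. The dense orbit accumulates on every invariant torus, whatever its frequency, so all these tori are Lyapunov unstable. For perturbations near a prescribed direction we get the following.

**Corollary C.** *In the setting of Theorem A, let $H_1$ be smooth with bounded derivatives, and fix $r$ and $\delta>0$. There is $N$ with the following property. Let $U_N$ be the set where $k\cdot\nabla H_0+k_0\ne0$ for all integer vectors with $0<|(k,k_0)|\le N$, and let $Z\subset U_N$ be compact. For every small $\varepsilon>0$ there is $\tilde H_1$ with $\|\tilde H_1-H_1\|_{C^r}<\delta$ such that, for each component $C$ of $U_N$, the closure of one orbit of $H_0+\varepsilon\tilde H_1$ contains $\mathbb T^n\times(Z\cap C)\times\mathbb T$.*

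Theorem A has a much stronger conclusion than the theorem of [GK], but it does not contain that theorem. I do not treat $n=2,3$, and for a dense set of directions $H_1$ I obtain finitely many orbits rather than one.

**Method.** In the spirit of Anosov and Katok [AK], we take a limit of systems that are integrable on an open dense set. At each step we create an invariant torus meeting two given open sets.

The basic observation is this. If $\int f=0$, then $I_1I_2+\epsilon f(\theta_1)$ is conjugate to $I_1I_2$ off $\{I_2=0\}$, by $I_1\mapsto I_1+\epsilon f(\theta_1)/I_2$. The tori with $I_2=\epsilon$ are stretched by an amount independent of $\epsilon$. So a torus can be stretched along a line contained in the energy surface, one of Nekhoroshev's channels [N], and then along a polygon of such lines (§3). A strictly convex surface contains no lines, but we create them in the action spaces of resonant islands (§§4–5). Extra actions serve as parameters, as in [FPSS]. Section 2 ensures that all the islands we create remain accessible at later steps.

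## 2. Structures and surgery

### 2.1. Conventions

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $d=n+1\ge5$ and $\Sigma_0=\mathbb T^d\times X_0$. For Theorem A take $X_0=\{I_0+H_0(I)=0\}$, with $I_0$ conjugate to time. We consider hypersurfaces $\Sigma$ that are graphs of compactly supported smooth functions over $\Sigma_0$, in a fixed tubular neighbourhood. Orbits are their oriented characteristics.

*Small* means arbitrarily small in $C^r$, for a fixed but arbitrary $r\ge3$. Each perturbation is small compared with everything constructed before it. A *bump* is a smooth function $\ge0$ that is positive exactly on an interval, equals $1$ on a smaller interval, and is monotone on either side.

A *fibration* of $\Sigma$ is a smooth fibration by Lagrangian tori of an open set $O$ of phase space, such that $O\cap\Sigma$ is dense in $\Sigma$ and is a union of fibres. Only the germ along $O\cap\Sigma$ matters. The fibres in $\Sigma$ are invariant, and we call them *tori*. They form a manifold $X$, whose components are called *cells*.

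Near an arc in a cell there are action–angle coordinates, in which $X$ is a hypersurface of action space. Two charts with the same actions differ by $\theta\mapsto\theta+dS(I)$, so charts given near the ends of an arc can be interpolated. *Rational coordinates* are affine coordinates on action space with rational linear part. An *integrable perturbation* moves $X$ slightly and keeps the fibration.

For a primitive vector $k\in\mathbb Z^d$, put $x=k\cdot\theta$ and use action coordinates $(y,q)$ with $k=\partial_y$. Functions of $(x,y,q)$ commute with $q$. A foliation by closed curves in the $(x,y)$-cylinders, depending smoothly on $q$, gives a Lagrangian fibration with actions $q$ and $\frac1{2\pi}\oint y\,dx$. We describe tori by these curves. A *regular level curve* is a component of a level set that contains no critical point.

The *fold* of $k$ is the set where $k$ is tangent to $X$ and the second fundamental form is nonzero on $k$. It has dimension $d-2\ge3$. By general position, the arcs chosen below in cells or folds can be taken embedded, with embedded images in the coordinates used, and disjoint except at prescribed endpoints.

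### 2.2. Pendula and tips

A *pendulum* is a function
$$E=K(y,q)+a(y,q)\,W(x,y,q)$$
with the following properties:

* $K_{yy}>0$, and $K_y=0$ at $y=m(q)$;
* $W(\cdot,m(q),q)$ is a Morse function with exactly two critical points;
* the amplitude $a\ge0$ is small, and $a(\cdot,q)$ is constant and maximal near $m(q)$.

Eliminating $y$ by convexity shows that, where $a(m(q),q)>0$, the function $E$ has exactly one minimum and one saddle. Its regular level curves are *ovals* around the minimum and two families of *essential* curves. The pendulum fibration consists of these curves and of the horizontal circles outside the support of $a$.

A *tip* is a Lagrangian torus $\{y=m(q_*),\,q=q_*\}\subset\Sigma\setminus O$ near which, in some chart, $\Sigma=\{E=\Phi(q)\}$ with the pendulum fibration. We require that $a>0$ exactly where $t<0$, for a function $t(q)$ that vanishes transversally at $q_*$ on $\{K(m(q),q)=\Phi(q)\}$. The tip *links* the cell of the nearby ovals, its *child*, with the cell of the other nearby tori, its *parent*.

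### 2.3. Pencils and horns

Let $S$ be a compact annulus or pair of pants. Let $u:S\to\mathbb R$ be constant on each boundary circle, with no critical point for the annulus and one interior saddle for the pants. Suppose a region of $(x,y,q)$-space is identified with $S\times N$ by a diffeomorphism that preserves $q\in N$. It need not be symplectic. Let $(A,B,t,s)$ be smooth coordinates on $N$, with $s\in\mathbb R^{d-4}$. A *pencil* is a hypersurface
$$A+F=0,\qquad F=B\,u(z)+\chi(t)\,g(z,s),\qquad z\in S,\tag{1}$$
where $g$ vanishes near $\partial S$. We also allow the *frozen* variant, in which $Bu$ is absent and the coordinates are $(A,t,s)$.

The fibration consists of the regular level curves of $F$ (first kind), and of the regular level curves of $u$ near which $F$ is a function of $(u,q)$ (second kind). By Sard's theorem these tori are dense, provided $d_zF\ne0$ on a dense subset of the complement of the tori of the second kind. This is automatic when $Bu$ is present. In the frozen variant it is a condition on $g$, which we call *tameness*.

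Suppose that $\chi$ is positive and nonincreasing for $t<0$, that it vanishes for $t\ge0$, and that the tori over $t=0$ are omitted from the fibration. Then the part of $\Sigma$ over $q=0$ is a *horn*.

Let $c$ be a regular level curve of $\lambda u+g(\cdot,0)$, with $\lambda=0$ in the frozen variant. The tori given by $c$ over $B=\lambda\chi(t)$, $s=0$, $t\uparrow0$ lie in one cell. The curve $c$ is contractible or isotopic to a boundary circle. The horn *links* that cell with the cell containing this boundary circle over small $t>0$. For contractible curves, and in the annulus, we use one fixed boundary circle.

### 2.4. The main proposition

A *structure* on $\Sigma$ is a fibration together with a set of tips and horns, called *gates*. Each gate must have a neighbourhood in which all other gates come from the same local model. The structure is *connected* if any two cells are joined by finitely many links. The standard fibration of $\Sigma_0$ has one cell, so it is connected.

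**Proposition 1.** *Let $\Sigma$ carry a connected structure, and let $\mathcal U,\mathcal V$ be open subsets of phase space meeting $\Sigma$. Then a small perturbation of $\Sigma$ carries a connected structure with a torus that meets both $\mathcal U$ and $\mathcal V$.*

*Proof of Theorems A and B.* Enumerate the pairs $(\mathcal U_j,\mathcal V_j)$ of members of a countable base of $\Sigma_0$, pulled back to the tubular neighbourhood. Given $\Sigma_{j-1}$, apply Proposition 1. Then tilt $X$ at the resulting torus to make its frequencies rationally independent. The flow on this torus is minimal, so the new hypersurface $\Sigma_j$ has an orbit segment from $\mathcal U_j$ to $\mathcal V_j$.

Having such a segment is a $C^2$-open condition. Take the $j$-th perturbation smaller than $2^{-j}\varepsilon$ in $C^{r+j}$, and so small that the earlier segments survive in the limit. The limit is a smooth graph, and Baire's theorem gives a residual set of dense forward orbits. In Theorem A the perturbations are compactly supported and their sum converges in every $C^k$ norm. So $P$ extends smoothly by zero, and orbits do not leave $U$. ∎

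*Proof of Corollary C.* Let $T$ be a Fourier truncation of $H_1$, of order $N$, within $\delta/2$ of $H_1$ in $C^r$. Let $\bar T(I)$ be its mean. Cover the finitely many nonempty sets $Z\cap C$ by connected open sets $U_C\Subset C$. Let $\zeta(I)$ have compact support in $U_N$ and equal $1$ near each $\overline{U_C}$. One step of averaging gives a symplectic map $\Psi=\mathrm{id}+O(\varepsilon)$, preserving time, with
$$(I_0+H_0+\varepsilon\bar T)\circ\Psi=I_0+H_0+\varepsilon\big(\bar T+\zeta(T-\bar T)\big)+O(\varepsilon^2).$$
Theorem A, applied to $H_0+\varepsilon\bar T$ on $U_C$, gives perturbations $P_C=O(\varepsilon^2)$. Define $\tilde H_1$ by
$$I_0+H_0+\varepsilon\tilde H_1=\Big(I_0+H_0+\varepsilon\bar T+\sum_C P_C\Big)\circ\Psi+\varepsilon(1-\zeta)(T-\bar T).$$
The last term vanishes on the preimages under $\Psi$ of the regions over the $U_C$, and these preimages cover the region over $Z$. ∎

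### 2.5. Surgery

A *surgery* is a small perturbation of $\Sigma$, with a change of fibration and gates, that preserves connectedness. Integrable perturbations are surgeries. For a modification in a compact region it suffices to check two things:

1. Every new torus is joined, by paths and links, to a torus outside the region.
2. Old paths and links that enter the region can be replaced.

Condition 2 is automatic when the region is a closed ball in a cell, or a thin neighbourhood of an arc or a tripod of tori. Indeed, paths can be pushed off such a region, and a tip at an end of the arc can be replaced by a neighbouring tip.

**Ribbon surgery.** Let $\gamma$ be a point or an arc in a fold. An end of $\gamma$ may be a tip, approached from the side $t>0$. Near $\gamma$ write $\Sigma=\{E=\Phi(q)\}$, where $E$ is a pendulum that is the given one near these tips and has zero amplitude elsewhere. This is possible because defining functions $K-\Phi$ with $K_{yy}>0$ can be patched by partitions of unity in $q$, and because Morse functions on the circle with two critical points form a connected set.

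Add to the amplitude a small function that is positive on $\gamma$ and supported in a thin tube. Every essential curve leaves the tube as $E$ increases. The ovals lie in one cell. This cell contains the children of the end tips, if there are any, and otherwise has a tip on the boundary of the tube. So condition 1 holds.

**Pencil surgery.** Suppose $\Sigma$ is a pencil with $g=0$, with no omitted tori and no gates. Add $\chi_0(B)\chi(t)g(z,s)$ to $F$. Here $g$ is small and compactly supported, and $\chi_0,\chi$ are bumps equal to $1$ near $0$. The support lies over a small box in $(B,t,s)$. In the frozen variant it may lie over a thin box around an arc, $\chi_0$ is omitted, and $g$ must be tame. Use the tori of the two kinds above, omit those over the right endpoint $t=t_1$ of $\operatorname{supp}\chi$ in this box, and list the resulting horns as gates.

Consider a modified torus of the first kind. Keep its curve, $s$ and the ratio $B/(\chi_0(B)\chi(t))$ fixed, and increase $t$. This is possible because $B\mapsto B/\chi_0(B)$ is a diffeomorphism from $\{\chi_0>0\}$ onto $\mathbb R$. The torus arrives at a horn. A torus of the second kind leaves the region as $t$ decreases. So condition 1 holds.

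**Lemma 2.** *After surgeries arbitrarily close to finitely many horns, any two given tori are joined by paths and links through tips only.*

*Proof.* Take a joining sequence of paths and links. Moving $s$ slightly, we may assume that its horns are distinct. Consider one of these links, given by $\lambda$ and $c$.

Choose $\tilde g(z,s)$ with small support in $s$, vanishing near $\partial S$ and equal to $g$ near $s=0$. Choose it, and a function $\lambda(s_1)$, so that along a segment of the $s_1$-axis the function $\lambda(s_1)u+\tilde g$ has a continuous family of regular level curves starting at $c$. Since $\tilde g$ can be prescribed freely near these curves, we can follow any isotopy of $c$. We end in a collar of the boundary circle to which $c$ is linked, with $\lambda=0$, as follows.

* If $c$ is not contractible, $\tilde g$ ends as a function of $u$ supported in the collar.
* If $c$ is contractible, it ends as a small oval of $\tilde g=\pm\beta(u)\big((u-u_0)^2+a(s_1)\cos\xi\big)$. Here $\xi$ is an angle on the collar and $\beta$ is a bump around $u_0$. The amplitude $a$ then decreases to zero and stays zero.

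In the frozen variant, make $\tilde g$ tame by adding a generic small multiple of a cut-off $\cos\xi$ for the intermediate values of $s_1$.

Take bumps $\chi_1(t)$ and $\chi_2(t)$, positive exactly on $(-\delta,2\delta)$ and $(\delta,2\delta)$, which agree near $2\delta$. Let $\zeta(s)$ be a radial bump around $0$, supported where $\tilde g=g$. Add to $F$ the function
$$\epsilon\chi_0(B)\big(\chi_1(t)\zeta(s)g+\chi_2(t)\tilde g\big).$$
Restore the tori over $t=0$ where $\chi_0\zeta>0$, and omit those over $t=2\delta$ as in a pencil surgery.

For fixed $s$, the function $F-Bu$ is a nonnegative multiple of $g$ on $t<\delta$, and of $\tilde g$ on $t>0$. Keeping the ratio of $B$ to this multiplier fixed identifies the old and new tori over $t<0$. It also carries each old link that has been affected to a horn at $t=2\delta$, with the same boundary circle. At the edge of $\operatorname{supp}\zeta$ we first move $s$ slightly. Old paths over $t>0$ can be pushed off the region, and the new tori are treated as in a pencil surgery. So this is a surgery.

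Now follow $c$ across $t=0$ and then along the $s_1$-axis. We arrive either in the cell of the boundary circle or at a tip whose parent is that cell. We add this tip to the gates. ∎

## 3. Stretching a torus

### 3.1. Slides

Suppose $\Sigma=\{A+Bu=0\}$ is a pencil with $g=0$, no omitted tori and no gates, and that the model extends slightly beyond $\partial S$. For the pants, assume also that $u$ is independent of $q$ in the coordinates $(x,y)$. Choose two boundary circles $c_0,c_1$, on opposite sides of the saddle level if there is a saddle. The part of $\Sigma$ over $q=0$ is a *slide* from the torus $c_0$ to the torus $c_1$.

The main example is a segment in $X$ with rational direction $\partial_y$, near which
$$X=\{A(q)+B(q)u(y,q)=0\},\qquad u_y\ne0,\quad dA\wedge dB\neq0,\tag{2}$$
and on which $A=B=0$.

A *chain* is a finite sequence of slides, each starting at the final torus of the preceding one, with no other intersections. Each slide must leave transversally to the hypersurface $\{B=0\}$ of the preceding one.

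**Lemma 3.** *If a chain starts at a torus meeting $\mathcal U$ and ends at a torus meeting $\mathcal V$, then finitely many surgeries produce a torus meeting both.*

*Proof.* Consider the first slide. Take $z_0\in c_0$ over which the initial torus meets $\mathcal U$. Join $z_0$ to $c_1$ by an arc transverse to the levels of $u$, and prolong the arc slightly at both ends. For each $q$, let $\tau$ be the time along the planar Hamiltonian flow of $u$, measured from the arc. Then $(\tau,u)$ are symplectic coordinates on a thin rectangle. We may choose the identification with $S\times N$ so that $\tau$ is also independent of $q$.

Let $u_i=u(c_i)$, and let $\beta(u)$ be a bump equal to $1$ near the interval between $u_0$ and $u_1$. Choose $f(\tau)$ with small support such that
$$\int f=0,\qquad f(0)=u_1-u_0,\qquad u_1-f(\tau)\in\operatorname{int}\{\beta=1\}.$$
Perform the pencil surgery with $g=\epsilon\zeta(s)\beta(u)f(\tau)$, where $\zeta$ is a cutoff equal to $1$ near $0$.

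Changing the signs of $B$ and $u$ beforehand if necessary, we may assume that $B$ increases along the second slide. Choose the supports so small that the second slide leaves them through the side given by $\chi_0(B)$ while $u$ is still close to $u_1$, and that the later slides are untouched.

Put $\lambda(q)=\epsilon\chi_0(B)\chi(t)\zeta(s)/B$. For $B\ge\epsilon$ we have $0\le\lambda\le1$. Near the part of the second slide where $B\geq\epsilon$, consider the time-one map of the Hamiltonian $\pm\lambda(q)\int_{-\infty}^\tau f$. This Hamiltonian extends by zero in $\tau$, because $\int f=0$. With the appropriate sign, the map preserves $q$ and $\tau$ and sends
$$u\mapsto u-\lambda(q)f(\tau).$$
It therefore carries the old hypersurface and its fibration exactly to the new ones. It is the identity outside the support of the surgery.

So the rest of the chain survives, with the second slide shortened to start at $B=\epsilon$. Its new initial torus is the curve $u=u_1-f(\tau)+O(\epsilon)$ over $q=O(\epsilon)$. This curve passes within $O(\epsilon)$ of $z_0$, so the torus meets $\mathcal U$. We continue by induction.

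For the last slide, choose the support of $f$ to miss a point of $c_1$ over which the final torus meets $\mathcal V$. The curve $u=u_1-f(\tau)$ over $B=\epsilon$, $t=s=0$ then gives a torus meeting both sets. ∎

### 3.2. Tracks

A *piece* is an arc in a cell near which, in rational coordinates $(q_0,p,J)$ with $p\in\mathbb R^{d-2}$,
$$X=\{q_0+h(p)+\omega J=0\},\qquad \omega\in\mathbb Q.\tag{3}$$
We require that the arc project to an embedded arc $\gamma$ in $p$-space. Near each point of $\gamma$, the function $h$ must be affine along all lines of some rational direction not tangent to $\gamma$. Such a direction is a *ruling*. We call $J$ the *height*.

A *track* is a finite sequence of pieces, consecutive ones meeting at a junction of one of two types.

* **Swap.** The two arcs have a common endpoint, near which $X=\{q_0+\mu(s)+\omega J+\omega'J'=0\}$. The first piece has height $J$ and $p=(s,J')$. The second has height $J'$ and $p=(s,J)$.
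* **Hub.** There is a chart without gates, with $q=(q_0,s,J)$, in which $\Sigma=\{q_0+\mu(s)+\omega J=0\}$. The fibration is that of a pendulum $u(x,y)$ independent of $q$. One arc ends at an oval and the other at an essential curve, over the same $q$. Both have height $J$, and $p$ consists of $s$ and the action of the curve. A pair of pants bounded by these two curves and a third level curve is included in the track.

Near a junction only $s$ varies along the arcs. The arcs and pants have no other intersections. When matching coordinates we allow rational affine changes of $p$, and of $q_0$ by a factor and an affine function of $p$; these preserve the form (3).

**Lemma 4.** *If a track starts at a torus meeting $\mathcal U$ and ends at a torus meeting $\mathcal V$, then after small perturbations that keep the fibration there is a chain with the same property.*

*Proof.* **Step 1: walls.** We treat the pieces in order. On each we choose a function $v(p)$ that equals a rational constant $c$ on $\gamma$ and has nonzero derivative along some ruling at each point of $\gamma$. We also choose a function
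$$G=J\,v(p)+G_0(p).$$
The germs at the initial end are dictated by the previous junction. Near the final end, where $J=J_*$, take $G=(J-J_*)v$. At a swap take $v=\pm J'+\text{const}$. At a hub take $v=bu+b'$, with $b\ne0$ chosen so that $v$ is rational on the other curve too. In both cases $G$ has the required form for the next piece.

To construct $v$ between the ends, cover $\gamma$ by consecutive intervals, each with one ruling. At each overlap choose a covector that annihilates $\dot\gamma$ but neither ruling, and interpolate. The sign of each new covector, including the last, is chosen to match the previous one.

Cut $G$ off outside a neighbourhood of the track, and add $\nu G$ to the equation of $\Sigma$, with $\nu\neq0$ small and rational. At a hub we do this near the whole pair of pants. The function $G$ is constant on tori, so the fibration is kept.

On each piece, the *wall* $\{v=c\}$ consists of segments with constant $p$ and rational direction $\partial_J-(\omega+\nu c)\partial_{q_0}$. We call them *vertical*. They are slides: (2) holds with $B=v-c$ and $u=\nu J$.

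At a swap, vertical segments of the two walls meet, each transversally to the other wall. At a hub, for each $s$, the pants at height $J_*$ is a slide with $B=\nu b(J-J_*)$. It joins the two walls with the required transversality. It remains to move along a wall.

**Step 2: blocks.** Divide $\gamma$ into short arcs. Near each, use rational coordinates $p=(y,s)$ in which $\partial_y$ is a ruling and the wall is a graph $y=y^0(s)$. Replace the short arc by the lift to the wall of a straight segment in $s$. Place these edges at heights close to the height of the piece, different from one another and from the heights of the junctions. Consecutive edges are then joined by vertical segments. Take disjoint thin neighbourhoods of the edges, called *blocks*. These are fixed before $\nu$ is chosen.

In each block, use a cutoff to replace $G$ by its first-order Taylor polynomial in $y-y^0(s)$. This does not change the 1-jet of $G$ on the wall. Near the edge we now have $X=\{q_0+H=0\}$ with
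$$H=\mu(s)+(\omega+\nu c)J+\big(b(s)+\nu w(s)J\big)\big(y-y^0(s)\big),\qquad w\ne0.$$
For a small rational $\delta\neq0$, the set $\{w(s)(y-y^0(s))=\delta\}$ is a second wall of vertical slides.

Let $\kappa$ be a very small rational vector in $s$-space. Let $H_\kappa$ be the function that equals $H$ on both walls and is affine along $\partial_y+\kappa\cdot\partial_s$. Since $H$ is affine in $y$, we have $H_\kappa-H=O(|\kappa|)$ in every $C^k$ norm. Fix two heights $J_a,J_b$ in the block. Replace $H$ by
$$H+\psi(J)(H_\kappa-H),$$
where $\psi=0$ near $J_a$ and $\psi=1$ near $J_b$, and cut the correction off inside the block. The correction vanishes on both walls and is small compared with $\nu$. So the vertical segments in both walls are still slides.

**Step 3: cycles.** Start at a point of the first wall and make four moves:

1. Go vertically to a height near $J_b$.
2. Cross to the second wall in the direction $\partial_y+\kappa\cdot\partial_s$.
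3. Go vertically to a height near $J_a$.
4. Return to the first wall along $\partial_y$.

In moves 2 and 4 the function $H$ is affine along all nearby parallel lines, and its slope has nonzero derivative in $J$. Choose the heights so that these slopes are rational. The two segments are then slides, with $u=y$ and with $B$ equal to the slope minus its chosen value. Consecutive segments satisfy the transversality condition.

One cycle changes $s$ by $\kappa\,(\delta/w(s)+o(1))$. Choose $\kappa$ with the right sign and almost parallel to the edge. Repeating the cycle, we follow the edge to its end with any prescribed accuracy. The values of $s$ advance strictly along a line, so the segments meet only at consecutive endpoints. We pass vertically to the next block, and through the junctions as in Step 1. There are finitely many blocks, so the total error is as small as we wish. ∎

## 4. Crossings

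### 4.1. Harmonic ribbons

Fix a Morse function $V\ge0$ on $\mathbb T$ with two critical points and with $V(x)=x^2$ near $0$.

Consider an arc in the fold of $k$, and a rational vector $e$ transverse to $X$ along it. Choose rational coordinates $q=(q_0,p)$ with $e=\partial_{q_0}$ modulo $k$. By the Malgrange preparation theorem, locally $X=\{\eta^2=\Phi(q)\}$ with $\eta=y-m(q)$ and $\partial_{q_0}\Phi\ne0$. Hence we can write
$$X=\{q_0+h(p)+\eta^2D(\eta^2,q)=0\},\qquad D\ne0.$$
The function $h$ is determined by $X$. So are the restrictions of $\eta$ and $D$ to $X$, since $m(q)$ is the midpoint of the two roots in $y$. Such presentations can therefore be patched by partitions of unity in $q$.

A ribbon is *harmonic* with *frequency* $\omega(p)$ if, near the arc,
$$E=\eta^2+\frac{\omega(p)^2}{4D(E,q)^2}\,V(x),\qquad \Sigma=\{q_0+h(p)+E\,D(E,q)=0\}.\tag{4}$$
Here $\omega$ is small and $\omega D\geq0$. The first equation defines a pendulum $E$ implicitly. Its small ovals are ellipses, with action $J=ED/\omega$. Thus the cell of ovals, for small $J>0$, is exactly
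$$q_0+h(p)+\omega(p)J=0.\tag{5}$$
A harmonic ribbon is prolonged from a tip by adding a small nonnegative function to $\omega^2$, with a cutoff in $\eta$.

### 4.2. Two ribbons

Let $(k_1,k_2)$ be part of a basis of $\mathbb Z^d$. Suppose that near the origin of rational coordinates $(q_0,y_1,y_2,s)$, with $k_i=\partial_{y_i}$,
$$X=\{q_0+f(y_1^2,y_2^2,s)=0\},\qquad \partial_1f\ne0,\quad\partial_2f\ne0.\tag{6}$$
Rescale $s_1$ so that the segment $|s_1|\le5$ of its axis lies in this neighbourhood. Put $q=(q_0,s)$ and write
$$f(E_1,E_2,s)=\mu(s)+E_1D_1+E_2D_2 .$$
By interpolating in $s_1$ between the two decompositions by divided differences, we arrange that $D_2$ is independent of $E_1$ for $s_1\le-1$, and $D_1$ is independent of $E_2$ for $s_1\ge1$. On $\{q_0+f=0\}$ each $E_i$ is a function of the other one and of $q$. So we may regard $D_i$ as a function of $(E_i,q)$, without changing $X$.

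Let $\alpha_1$ be a bump that is positive on $(-4,2)$ and equals $1$ on $[-3,1]$. Let $\alpha_2(s_1)=\alpha_1(-s_1)$. Put $\omega_i(s)=\pm\epsilon\,\alpha_i(s_1)\alpha(s_2,\dots)$, with the sign of $D_i$, where $\alpha$ is a radial bump and $\epsilon$ is small and rational. Define
$$E_i=y_i^2+\frac{\omega_i(s)^2}{4D_i(E_i,q)^2}V(x_i)\,\beta(y_i)\beta_0(q_0+\mu(s)),$$
$$\Sigma=\{q_0+\mu(s)+E_1D_1(E_1,q)+E_2D_2(E_2,q)=0\},$$
where $\beta,\beta_0$ are narrow bumps around $0$. The perturbation has small compact support: on $X$, if $q_0+\mu$ and one $y_i$ are small, then so is the other. The functions $q,E_1,E_2$ commute, and we use the product of the two pendulum fibrations. We call this a *crossing*.

Near the $s_1$-axis, the tori with two small ovals form the hypersurface
$$q_0+\mu(s)+\omega_1(s_1)J_1+\omega_2(s_1)J_2=0.\tag{7}$$
We fix one of them with $s=0$ and call it the *centre*. On the side $s_1<0$ there are two kinds of harmonic tips on the axis.

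* The *outer tip* is the tip of pendulum 1 at $s_1=-4$, $y_2=0$. Its parent is the original cell. In (4) it has $p=(y_2,s)$ and $h=\mu(s)+y_2^2D_2(y_2^2,s)$.
* An *inner tip* is a tip of pendulum 2 at $s_1=-2$, with any small $J_1>0$. Its parent is the child of the outer tip. In action–angle variables for pendulum 1, it has $p=(J_1,s)$ and $h=\mu(s)+\omega_1J_1$, with $\omega_1$ a rational constant.

The side $s_1>0$ is the same with the indices exchanged.

**Lemma 5.** *Forming a crossing is a surgery.*

*Proof.* The tori are parametrized by $(E_1,E_2,s)$ and by a sign for each essential curve. The saddle value $E_i^*$ is a $C^1$-small function of these parameters. For an essential curve, use $E_i-E_i^*>0$ as the parameter. If both curves are essential, increasing these parameters leads out of the region.

If the $i$-th curve is an oval, the admissible $E_i$ form an interval with left endpoint $0$. This interval is nonempty exactly when the amplitude is positive at $E_i=0$. So we can shrink the ovals, and then decrease the parameter of the essential curve, if there is one, until $\beta_0=1$. We then move $s$ to the axis and along it. A torus with two ovals reaches an inner tip, and a torus with one oval reaches an outer tip. ∎

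### 4.3. Creating the symmetry

Condition (6) is special. We now produce it from a condition on the 2-jet.

A *corner* consists of a torus, a rational vector $e$ and a pair $(k_1,k_2)$ that is part of a basis of $\mathbb Z^d$, with the following property. In rational coordinates $(I_0,I)$ centred at the torus, with $e=\partial_{I_0}$, we have $X=\{I_0+h(I)=0\}$ and $dh(0)=0$. The vectors $k_i$ lie in $\{I_0=0\}$. The form $Q=h''(0)$ is rational and nondegenerate, with $Q(k_1,k_2)=0$ and $Q(k_i,k_i)\ne0$.

**Lemma 6.** *Surgeries arbitrarily near a corner produce a crossing with $\partial_{q_0}=e$. Its outer tips are joined to the unmodified parts of the folds of $k_1$ and $k_2$ by arcs in these folds, along which $e$ is transverse to $X$. If the corner torus meets a given open set, the centre can be made to meet it too.*

*Proof.* Fix $j\ge3$. For a rational $k\notin\operatorname{span}(k_1,k_2)$ with $Q(k,k)\ne0$, put
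$$\Pi_k(I)=\operatorname{sign}Q(k,k)\cdot Q(k,I)^j.$$

*Claim.* For any $c>0$, we can replace the corner by a nearby one, with the same $k_1,k_2,e,Q$ and joined to the same folds, at which the Taylor polynomial $T_jh$ of order $j$ is replaced by $T_jh+c\Pi_k$.

Scale $k$ so that it is primitive. Choose a rational $v$ with $Q(v,k_1)=Q(v,k_2)=0$ and $Q(v,k)=-1$. First add to $h$, near $0$, a small polynomial $R$ with terms of degrees $2,\dots,j$, to be determined. Let $Q_R$ be the new Hessian at $0$.

Write the hypersurface near the fold of $k$ as $\eta^2=\Phi(q)$. Make a ribbon surgery at $0$, with fixed cutoffs, so that near $0$ the equation becomes
$$\eta^2+a\cos x=\Phi(q),\qquad a^2=\tau\delta^{j+2}.$$
Here $\tau>0$ is fixed, and $\delta$ is rational and tends to $0$. On an essential curve the new action is $m(q)+\eta'$, where $\eta'$ is the mean of $\pm\sqrt{\Phi-a\cos x}$. Inverting this relation gives
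$$\Phi=\eta'^2+\frac{a^2}{8\eta'^2}\,\Theta\!\left(\frac a{\eta'^2}\right),\qquad \Theta\text{ smooth near }0,\quad\Theta(0)=1.$$

Let $I_0+h_{\delta,R}(I)=0$ be the resulting equation in the new actions. At $0$, the quotient $(I_0+h+R)/(\eta^2-\Phi)$ equals $Q_R(k,k)/2$, and $d\eta=Q_R(k,\cdot)/Q_R(k,k)$ on $\{I_0=0\}$. Therefore
$$\delta^{-j}\,(h_{\delta,R}-h-R)(\delta\xi)\ \longrightarrow\ \frac{\tau\,Q_R(k,k)^3}{16\,Q_R(k,\xi)^2}$$
in $C^\infty$ for $\xi$ near $v$, uniformly in small $R$.

At the point $\delta\xi$, consider the pair formed by $\delta^{-1}dh_{\delta,R}$ and the Taylor terms of $h_{\delta,R}$ of degrees $2,\dots,j$. This pair converges uniformly to
$$\left(Q_R(\xi,\cdot),\ \ T_jh+R+\frac{(j+1)\,\tau\,Q_R(k,k)^3}{16\,(-Q_R(k,\xi))^{j+2}}\,Q_R(k,\cdot)^j\right).$$
The last term has degree $j\ge3$ and depends only on $\xi$ and $Q_R$. So this map of $(\xi,R)$ is triangular, and it is a local diffeomorphism at $(v,0)$. Choose $\tau$ so that its value there is $(Q(v,\cdot),\,T_jh+c\Pi_k)$. By Brouwer's theorem, for small $\delta$ this exact value is attained at some $(\xi,R)$ arbitrarily near $(v,0)$. The differential $\delta Q(v,\cdot)$ is rational and annihilates $k_1$ and $k_2$. Absorbing it into $I_0$ gives the new corner.

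To join it to the folds, take in each old fold an arc leaving $0$ with velocity $v$. Choose the cutoffs so that the arc meets their support only in its initial part, where $|\eta|$ grows linearly. Where $|\eta|\ge\text{const}\cdot\delta$, the difference $h_{\delta,R}-h-R$ is $O(\delta^{2})$ in $C^1$ and $O(\delta)$ in $C^2$. By the implicit function theorem, the part of the arc beyond $\delta v$ persists in the new fold and is joined there to the new corner. This proves the claim.

Let $\Gamma$ be the group of order four generated by the $Q$-orthogonal reflections in $k_1$ and $k_2$. It permutes the $\Pi_k$. These polynomials span the homogeneous polynomials of degree $j$, because $Q$ is nondegenerate and the admissible $k$ are dense. Write the part of $h$ of degree $j$ as $\sum c_k\Pi_k$ over a finite $\Gamma$-invariant set of $k$. Use the claim to add $(C-c_k)\Pi_k$ for each $k$, with $C$ large. The part of degree $j$ is now invariant.

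Do this for $j=3,\dots,r$. Then $h$ differs from its $\Gamma$-average by $O(|I|^{r+1})$. So a $C^r$-small integrable perturbation, supported in a tiny ball, makes $h$ invariant near $0$. By Whitney's theorem that a smooth function even in $y_1$ and in $y_2$ is a smooth function of $y_1^2,y_2^2$, we obtain (6). Form the crossing there.

The symmetric torus is $C^0$-close to the original one. The origins of the angles $x_1,x_2$ are arbitrary, so the centre can pass near any given point of that torus. ∎

### 4.4. Routes

**Lemma 7.** *Take two points of a cell, each on a given fold and each with a given rational vector transverse to $X$. After an integrable perturbation near an arc joining them, there is a finite sequence of arcs in folds, called legs, which meet at distinct corners. There is at least one corner. The first and last legs lie in the given folds and end near the given points. Each leg, in the fold of a vector $k$, has a rational transverse vector that is proportional modulo $k$ to the vectors specified at its two ends.*

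*Proof.* Suppose first that one vector $e$ is transverse along the arc and is the one given at both ends. Then $X=\{I_0+h(I)=0\}$ over a connected neighbourhood $\Omega$ of the arc. Perturb $h$ so that $h''$ is nondegenerate at the ends, and add a generic small quadratic form. Then $h''$ has rank at least $2$ on the arc, hence on $\Omega$ after shrinking it. It is also nondegenerate on an open dense set $\Omega'$.

For the moment allow real directions $k$ with $h''(k,k)\ne0$, which we call non-null. Their folds are the level sets of $k\cdot\nabla h$. Allow moves along folds, and turns at points of $\Omega'$ from $k$ to an $h''$-orthogonal non-null direction. We show that any two pairs $(I,k)$ with $I\in\Omega'$ are connected by such moves.

At a single point, two directions spanning a nondegenerate plane have a common orthogonal non-null direction. Any two non-null directions are therefore connected, through a generic third one. So we only need to connect points.

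Near any point of $\Omega$ there are non-null $k_1,k_2$ such that $k_1\cdot\nabla h$ and $k_2\cdot\nabla h$ are the first two coordinates of a box. If the box lies in $\Omega'$, any two of its points are connected by two folds. Hence the equivalence classes are open in $\Omega'$. In a general box, given $I,I'\in\Omega'$, choose $I''\in\Omega'$ whose first coordinate is near that of $I$ and whose second is near that of $I'$. It is connected to points near $I$ and near $I'$, hence to both. Thus there is a single class. The argument also works after deleting a point from $\Omega$.

Let $I^*$ be the final point. Choose a fold through $I^*$ whose direction is orthogonal to the given one. Reach this fold by moves with no turn at $I^*$, follow it to $I^*$, and make the last turn there. Now make the other turning points distinct: in order, move each slightly along its incoming fold, and keep the outgoing direction orthogonal. The mismatch at $I^*$ is arbitrarily small, while $I^*$ stays at a fixed distance from the other turning points. A small perturbation of $h$ near $I^*$ removes it.

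Each leg corresponds to the vector $(-k\cdot\nabla h,k)\in\mathbb R^d$. Replace the vectors of the intermediate legs, one at a time, by primitive integer vectors with nearby directions, so that consecutive pairs are parts of bases. To do this, take an integer approximation $v$ of the direction. Since $d\geq4$, there is a primitive integer form $\ell$ vanishing on $v$ and on the at most two neighbours already fixed. Take $Mv+w$, where $w\in\mathbb Z^d$, $\ell(w)=1$ and $M$ is large.

At each turning point, tangency and orthogonality of the two vectors are now rational linear conditions on the 2-jet of $h$, and they hold approximately. A small perturbation makes the first and second derivatives rational and the conditions exact. The legs persist.

In general, divide the arc into subarcs with rational transverse vectors $e_j$, the first and last being the given ones and consecutive ones being independent. At each division point, the plane spanned by $e_j,e_{j+1}$ meets $TX$ in a line. Perturb $X$ so that this line is spanned by an integer vector $k$ and the point lies in the fold of $k$. Then $e_j$ and $e_{j+1}$ are proportional modulo $k$. Apply the first case to each subarc, with distinct endpoints on these common folds. A last small perturbation restores any corner that was slightly disturbed. ∎

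The rational approximation in this proof also shows that any torus can be made into a corner by an integrable perturbation.

## 5. Joining crossings by tracks

Equation (5), with $\omega$ a rational constant, has the form (3), except that $h$ need not have rulings. Rulings cannot in general be created by a small change of $h$. The next lemma changes $h$ by a large amount through small changes of $\Sigma$. The mechanism is the one by which a magnetic field flattens kinetic energy into Landau levels.

**Lemma 8.** *Let $\gamma$ be an embedded arc in $p$-space and let $J_*>0$. Suppose that $X=\{q_0+h(p)+\omega J=0\}$ near $\gamma\times\{J_*\}$, with $\omega\in\mathbb Q$. Let $\sigma(p)$ be a function that parametrizes $\gamma$, and let $[\sigma_0,\sigma_1]$ be interior to its range on $\gamma$. Suppose that $\phi(p)$ vanishes for $\sigma\notin[\sigma_0,\sigma_1]$, and that $\phi=d\phi=0$ on $\gamma$. Then surgeries near the interior of the arc replace it by an arc of tori near which*
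$$X=\{q_0+h(p)+\phi(p)+\tilde\omega(\sigma)J=0\}.$$
*Here $\tilde\omega=\omega$ near the ends, and $\tilde\omega$ is a rational constant near $[\sigma_0,\sigma_1]$.*

*Proof.* Take coordinates $(\sigma,\xi_1,\xi_2,\dots)$ with $\gamma=\{\xi=0\}$. Write $\phi=\sum\xi_j\phi_j$ with $\phi_j=0$ on $\gamma$. Let $\vartheta(\sigma)$ be a bump equal to $1$ on $[\sigma_0,\sigma_1]$ and vanishing near the ends. For large $M$, the functions $\ell_j^\pm=M\xi_j\pm\phi_j/(4M)$ vanish on $\gamma$ with nonzero differential, and
$$\phi=\sum_j\big((\vartheta\ell_j^+)^2-(\vartheta\ell_j^-)^2\big).$$
It suffices to add one term $\pm b^2$, with $b=\vartheta\ell$, while keeping the coefficient of $J$ a rational constant near $\operatorname{supp}\vartheta$. We then iterate.

Let $k$ be the primitive positive multiple of $\partial_J-\omega\partial_{q_0}$, with angle $x$. The hypersurface is a frozen pencil with $A=q_0+\omega J+h(p)$ and $u=J$. Since $\dim p\ge3$, there are coordinates $(t,s)$ on $p$-space with $t=0$ on $\gamma$ and with $\sigma,\ell$ among the $s$. Perform the pencil surgery that adds
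$$\nu\,\rho(p)\,\beta(J)\big(J-2\lambda\sqrt J\cos x\big),\qquad \lambda=b/\sqrt{|\nu|}.$$
Here $\nu\neq0$ is rational and $\beta$ is a bump around $J_*$. The cutoff $\rho$ is a product of bumps in the coordinates $(t,s)$. Near $\gamma$ it depends only on $\sigma$, and it equals $1$ there for $\sigma$ near $\operatorname{supp}\vartheta$. The perturbation is tame, because its $x$-derivative is nonzero on a dense subset of $\{\rho\beta\lambda\ne0\}$. Its size is $O(\sqrt{|\nu|})$.

Put $\zeta=\sqrt J\,e^{ix}$. Then $J-2\lambda\sqrt J\cos x=|\zeta-\lambda|^2-\lambda^2$. Close enough to $\gamma$, $\lambda$ is small, and the curves near $J=J_*$ are the circles $|\zeta-\lambda|^2=J'$. Comparing enclosed areas shows that the mean of $J$ over $x$ on such a circle is $J'$. So $J'$ is the new action, and the new equation is
$$A+\nu\rho J'-\operatorname{sign}(\nu)\,b^2=0.$$
Either sign of $\nu$ is allowed. ∎

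**Lemma 9.** *Let $\gamma$ be an arc in the fold of $k$, from an outer tip of one crossing to an outer or inner tip of another. Suppose that it leaves both tips in the $s_1$-direction. Suppose also that some rational vector is transverse to $X$ along $\gamma$ and is proportional modulo $k$ to the vectors $\partial_{q_0}$ of both crossings. Then surgeries near $\gamma$ and near the two $s_1$-axes produce a track joining the two centres. Such tracks on opposite sides of a crossing meet at its centre in a swap.*

*Proof.* We describe each end as lying on the side $s_1<0$ of its crossing.

**Step 1.** Join the two tips by a harmonic ribbon along $\gamma$. Take its frequency to be a nonzero rational constant, except very near the tips, where it is a function of $s_1$. Fix $J_*>0$ so small that (5) holds near $\gamma\times\{J_*\}$. At an outer tip, we require this also along the axis up to the inner tip.

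**Step 2.** We choose $\phi$, with $\phi=d\phi=0$ on $\gamma$, that creates rulings.

Near an inner tip, $h=\mu(s)+\omega_1J_1$ already has the ruling $\partial_{J_1}$, and we take $\phi=0$. Near an outer tip we take
$$h+\phi=\mu(s)+\varrho(s_1)\,y_2^2D_2(y_2^2,s).$$
Here $\varrho$ falls from $1$ to $0$ on an interval beyond the tip where the frequency is already constant. Where $\varrho=0$, the direction $\partial_{y_2}$ is a ruling.

For the rest of $\gamma$, let $\Lambda$ be a rational line or plane not containing $\dot\gamma$ at some point. Take linear coordinates $(w,w')$ in which $\Lambda$ is the $w$-space. Locally $\gamma$ lies in a graph $w=w^0(w')$. The first-order Taylor polynomial of $h$ in $w-w^0(w')$ is affine along $\Lambda$ and has the same 1-jet as $h$ on $\gamma$. Two such functions with a common ruling can be patched by a cutoff that is constant along this ruling.

Cover $\gamma$ by short consecutive intervals with rational directions $v_j$ not tangent to $\gamma$, the first and last being the rulings already chosen. Since $\dim p\ge3$, we can arrange that $\dot\gamma\notin\operatorname{span}(v_j,v_{j+1})$ at each overlap. Use this plane at the overlap and the line $\mathbb Rv_j$ in between. Patching gives $h+\phi$.

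Apply Lemma 8 on the part of $\gamma$ where the frequency is constant, with $\sigma$ a function of $s_1$ near each end. The middle of the arc is now a piece with height $J$.

**Step 3: an end at an inner tip.** Here $J=J_2$. Equation (7) holds from the centre along the axis into the new ribbon, with $\omega_1$ a rational constant and with $\omega_2$ modified. Take an arc in this region along which $s_1$ decreases, and along which $J_1,J_2$ are adjusted to stay in the region. It is a piece with height $J_1$ and ruling $\partial_{J_2}$. Once $\omega_2$ has reached its final constant value, a swap joins it to the middle piece.

**Step 4: an end at an outer tip.** Here $J=J_1$. Consider the arc $y_2=0$, $J_1=J_*$ along the axis, from the inner tip into the region where $\varrho=0$. Near it,
$$X=\{q_0+\mu(s)+\omega_1(s_1)J_1+\varrho(s_1)\,y_2^2D_2(y_2^2,s)=0\},$$
where $\omega_1$ includes the changes made in Steps 1 and 2.

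Prolong the harmonic pendulum $E_2$ from the inner tip along this arc, and replace $y_2^2$ by $E_2$ in the equation. Let its frequency $\omega_2$ in (4) become a small nonzero rational constant before $s_1=-3$. Where $\varrho=0$, the choice of $E_2$ affects only the fibration. There we deform $E_2$ to a pendulum $y_2^2+a(y_2)V(x_2)$ that is independent of the parameters near the arc, and further on we cut it off. This is a surgery, by the verification given for ribbons, in which the factor $\varrho$ plays no role.

The tori with two small ovals now satisfy
$$q_0+\mu(s)+\omega_1(s_1)J_1+\varrho(s_1)\omega_2(s_1)J_2=0.$$
As $s_1$ decreases from $0$, first $\omega_2$ varies, then $\omega_1$, and then $\varrho$. These changes occur on disjoint intervals, outside which the coefficients are rational constants. So, adjusting $J_1,J_2$ as in Step 3, we get three pieces with heights $J_1,J_2,J_1$, joined by swaps. In each, the other action gives the ruling.

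The last piece ends at an oval in the region where $\varrho=0$ and the pendulum is independent of the parameters. Displace the end of the middle piece slightly in $y_2$, so that it avoids the support of this pendulum and ends at an essential curve over the same $q$. This junction is a hub.

In both cases the piece leaving a centre towards $s_1<0$ has height $J_1$. On the side $s_1>0$ it has height $J_2$. So two such pieces meet in a swap. ∎

## 6. Proof of Proposition 1

The tori are dense in $\Sigma$, so we can choose distinct tori meeting $\mathcal U$ and $\mathcal V$. Make them into corners. By Lemma 6, replace these by crossings whose centres meet $\mathcal U$ and $\mathcal V$. Choose an inner tip of each crossing and call it *active*.

By Lemma 2 there is a sequence of cells $C_0,\dots,C_N$ in which $C_0$ and $C_N$ are the parents of the two active tips, and consecutive cells are linked by tips. Shortening the sequence, we may assume the cells are distinct. Call the linking tips *passive*. Tips come in families, so we may take all the tips involved to be distinct.

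We treat the cells one at a time, always treating the parent of a passive tip before its child. This is possible because the links form a path. When the turn of $C_j$ comes, it will be the parent of two designated tips, one for each of its sides:

* at an end of the sequence, the initial active tip;
* if $C_j$ is the parent in the link on that side, that passive tip;
* if $C_j$ is the child, an active tip produced when the neighbouring cell was treated.

To treat $C_j$, follow the folds a short way out of its two designated tips. At an active tip go in the $s_1$-direction, and specify the transverse vector $\partial_{q_0}$ of its crossing. At a passive tip specify any rational transverse vector. Apply Lemma 7, keeping the perturbations away from the initial parts of these two arcs. Then apply Lemma 6 at every corner. The legs now run between outer tips of consecutive crossings, except that the first and last end at the designated tips. We make them disjoint and let them leave the outer tips in the $s_1$-direction.

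For a leg between two outer tips, or between an outer tip and an active tip, apply Lemma 9. This joins the centres of the two crossings by a track.

For a leg between an outer tip and a passive tip, perform a ribbon surgery. The children of these two tips become one cell. That cell is therefore the parent of the inner tips on the same side of the crossing. Declare one of them active. It is the designated tip for the child cell.

Each step takes place near finitely many arcs. By general position, these avoid the tracks already built and the arcs reserved for later steps, including paths in the untreated cells and arcs from the centres to the active tips.

When all the cells have been treated, the crossings form a single sequence from the first initial crossing to the second. Consecutive centres are joined by tracks, and at each intermediate centre the two tracks lie on opposite sides. By Lemma 9 they combine into one track, from a torus meeting $\mathcal U$ to a torus meeting $\mathcal V$. Lemma 4 turns this track into a chain, and Lemma 3 gives a torus meeting both sets.

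We used finitely many surgeries, each arbitrarily small, so the total perturbation is small and the final structure is connected. ∎
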